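\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\de}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title[Stable extremal domains of the sphere]{Stable extremal domains of the sphere are geodesic balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the overdetermined problem
\[
\left\{\begin{array}{ll}
-\Delta u=f(u) & \text{ in }\Omega,\\
u=0,\quad \de_\nu u=-c<0 \qquad & \text{ on }\de\Omega,
\end{array}\right.
\]
where $\Omega$ is a smooth domain of the sphere $\Sp^n$, $n\ge2$, of any size and topology, and $f$ is subject to no structural condition. We prove that if the Morse index of $u$, computed by letting the boundary move, is at most $\max\{1,n-2\}$, then $\Omega$ is a geodesic ball and $u$ is radially decreasing. There are other solutions of index $n+2$.

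As a consequence, in every dimension geodesic balls are the only stable extremal domains of $\Sp^n$ for the first Dirichlet eigenvalue and for the torsional rigidity.
\end{abstract}

\maketitle

{\small\noindent{\bf Keywords:} overdetermined problems, extremal domains, stability, symmetry and monotonicity, Morse index.}

\section{Introduction}
The subject of this paper is the symmetry of classical solutions of
\begin{equation}\label{P}
\left\{\begin{array}{ll}
-\Delta u=f(u) & \text{ in }\Omega,\\
u=0,\quad \de_\nu u=-c \qquad & \text{ on }\de\Omega.
\end{array}\right.
\end{equation}
Here $\Omega$ is a smooth domain of the unit sphere $\Sp^n\subset\R^{n+1}$, $n\geq2$, by which we mean the interior of a compact connected $n$-dimensional submanifold with nonempty $C^\infty$ boundary. The outer unit normal is $\nu$, and $c>0$ is a constant. We only ask that $f\in C^{1,\alpha}_{loc}(\R)$ for some $\alpha\in(0,1)$.

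The main example is $f(u)=\lambda u$ with $u>0$. Then \eqref{P} says that $\Omega$ is an \emph{extremal domain}, that is, a critical point of the first Dirichlet eigenvalue $\lambda_1$ under deformations preserving the volume, see \cite{EI}. The choice $f\equiv1$ corresponds in the same way to the torsional rigidity.

In $\R^n$ the only bounded smooth domains carrying a positive solution are balls, by Serrin's theorem \cite{Se}. The moving plane method gives the same conclusion for domains contained in a hemisphere, see \cite{Mo} and \cite{KP}, and for a class of nonlinearities rigidity also holds for simply connected domains of $\Sp^2$, see \cite{EM}. For general domains of the sphere it fails. Bands around an equator are extremal, and further solutions come from isoparametric hypersurfaces \cite{Sh}, from bifurcation of bands \cite{FMW} and, for suitable $f$, from perturbations of large balls \cite{RSW}.

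The situation resembles that of closed hypersurfaces of constant mean curvature in $\Sp^n$. These are abundant, but by the theorem of Barbosa, do Carmo and Eschenburg \cite{BCE} the stable ones are round. One is thus led to ask whether a \emph{stable} extremal domain, namely one at which the second variation of $\lambda_1$ under volume preserving deformations is nonnegative, must be a geodesic ball. Cavalcante and Nunes \cite{CN} proved this for $n=2$, and in higher dimensions when $\de\Omega$ is a minimal hypersurface. As far as we know the question has remained open for every $n\ge3$. We answer it here, as a consequence of a result on all solutions of \eqref{P} of low Morse index.

Let $H=\dv_{\de\Omega}\nu$ be the mean curvature of $\de\Omega$. When both $u$ and $\Omega$ are allowed to vary, the quadratic form associated with \eqref{P} is
\begin{equation}\label{Q}
Q(\varphi):=\int_\Omega|\nabla\varphi|^2-f'(u)\varphi^2+\int_{\de\Omega}\beta\varphi^2,
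\qquad \beta:=H-\frac{f(0)}c .
\end{equation}
The Morse index $m(u)$ is the largest dimension of a subspace of $H^1(\Omega)$ on which $Q$ is negative definite. Our main result is the following.

\begin{theorem}\label{teo:1}
Let $u$ be a solution to \eqref{P} such that
\[m(u)\le\max\{1,n-2\}.\]
Then $\Omega$ is a geodesic ball and $u$ is a strictly decreasing function of the distance from its center.
\end{theorem}

When the solution has a rotational symmetry to begin with, a larger index can be allowed.

\begin{theorem}\label{teo:2}
Let $u$ be a solution to \eqref{P}. Suppose that $\Omega$ and $u$ are invariant under the rotations of some two-dimensional subspace of $\R^{n+1}$, acting trivially on its orthogonal complement, and that
\[m(u)\le n+1.\]
Then the conclusion of Theorem \ref{teo:1} holds.
\end{theorem}

Wide equatorial bands have index exactly $n+2$, see Proposition \ref{prop:band}. Hence the bound in Theorem \ref{teo:2} is optimal, and the one in Theorem \ref{teo:1} cannot be raised by more than three.

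To state the application to stable domains, let
\[S_q(\Omega):=\inf\Big\{\int_\Omega|\nabla v|^2:\ v\in H^1_0(\Omega),\ \int_\Omega|v|^q=1\Big\},\]
so that $S_2=\lambda_1$ and $1/S_1$ is the torsional rigidity. We call $\Omega$ \emph{stable for $S_q$} if
\begin{equation}\label{stable}
\liminf_{t\to0}\frac{S_q(\Phi_t(\Omega))-S_q(\Omega)}{t^2}\ge0
\end{equation}
for every smooth family of diffeomorphisms $\Phi_t$ of $\Sp^n$ with $\Phi_0=\mathrm{id}$ and $|\Phi_t(\Omega)|=|\Omega|$. For $q=1,2$ the function $t\mapsto S_q(\Phi_t(\Omega))$ is smooth, and \eqref{stable} is the usual requirement that the first variation vanish and the second be nonnegative.

\begin{theorem}\label{teo:3}
For every $n\ge2$, a smooth domain of $\Sp^n$ is stable for $\lambda_1$, or for $S_1$, if and only if it is a geodesic ball. When $n\ge4$ the same is true for $S_q$ with $2<q<\frac{2n}{n-2}$.
\end{theorem}

In particular the Faber--Krahn and Saint-Venant problems on the sphere have no smooth connected local minimizers besides the global ones.

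We now describe the obstacles and the method. As a form on the normal displacements of $\de\Omega$, the second variation contains a Dirichlet-to-Neumann operator, so the pointwise computations of \cite{BCE} are not available. The reflection arguments of \cite{L} and \cite{Ma} use competitors far from $\Omega$ and need global minimality. The symmetry theorems for solutions of low Morse index in \cite{P} and \cite{PW} concern a fixed symmetric domain and need $f$ or $f'$ to be convex.

We attach to each three-dimensional subspace $P\subset\R^{n+1}$ three test functions. They are the derivatives of $u$ along the conformal gradient fields of the two-spheres which are the orbits of $O(P)$. Summing a second variation over conformal fields is a classical device, see \cite{LS} and \cite{X}. We apply it only along the orbits, and find that the sum is zero for every $P$. This leaves us free to choose $P$, and a topological lemma from \cite{D} and \cite{ZV} gives a $P$ for which the three functions are orthogonal to $n-2$ prescribed eigenfunctions. They then solve the linearized equation, and this turns out to force invariance under $O(P)$. Theorem \ref{teo:2} finishes the proof.

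Two steps adapt techniques from \cite{P} and \cite{PW}, whose versions for sectors are in \cite[Propositions 2.2 and 4.1]{G}. One is the topological choice of a test function orthogonal to the negative eigenfunctions. The other is the proof of monotonicity by recognizing an angular derivative as a first eigenfunction. The count of negative directions in Theorem \ref{teo:2} is related to those in \cite{AP} and \cite{GW} for fixed Euclidean domains. For $n=2$ we use a standard nodal argument in the manner of \cite{C} and \cite{RV}.

Finally we mention what is not proved here. We do not know whether Theorem \ref{teo:1} holds under the sole assumption $m(u)\le n+1$. That would also extend the last part of Theorem \ref{teo:3} to $n=2,3$.

\section{Notations and preliminary results}\label{se:2}
Let $u$ be a solution to \eqref{P}. By Schauder theory $u\in C^{3,\alpha}(\bar\Omega)$. The symbols $\nabla$, $D^2$, $\dv$ and $\Delta$ refer to $\Sp^n$, and tangent vectors are regarded as vectors of $\R^{n+1}$. We write $Q(\cdot,\cdot)$ for the bilinear form of \eqref{Q}, and $\ker Q$ for the set of $\varphi\in H^1(\Omega)$ such that $Q(\varphi,\cdot)=0$.

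Let $\varphi_1,\varphi_2,\dots$ be an orthonormal basis of $L^2(\Omega)$ made of eigenfunctions of
\[-\Delta\varphi-f'(u)\varphi=\mu\varphi\ \text{ in }\Omega,\qquad \de_\nu\varphi+\beta\varphi=0\ \text{ on }\de\Omega,\]
ordered by increasing eigenvalue. Exactly $m(u)$ eigenvalues are negative. Therefore, if $m(u)\le\ell$ and $\varphi\in H^1(\Omega)$ is $L^2$-orthogonal to $\varphi_1,\dots,\varphi_\ell$, then
\begin{equation}\label{minmax}
Q(\varphi)\ge0,\quad\text{ with equality only if }\varphi\in\ker Q .
\end{equation}
For $a,b\in\R^{n+1}$ we introduce a rotation field and the corresponding angular derivative,
\[K_{a,b}(x):=(a\cdot x)b-(b\cdot x)a,\qquad v_{a,b}:=K_{a,b}\cdot\nabla u\in C^2(\bar\Omega).\]

\begin{lemma}\label{lem:ker}
We have $v_{a,b}\in\ker Q$. If $v_{a,b}\equiv0$, the rotations generated by $K_{a,b}$ preserve $\Omega$ and $u$.
\end{lemma}
\begin{proof}
Write $K=K_{a,b}$ and $v=v_{a,b}$. A Killing field commutes with $\Delta$, so $-\Delta v=f'(u)v$. On $\de\Omega$ we have $\nabla u=-c\nu$. Differentiating $|\nabla u|^2=c^2$ along $\de\Omega$ gives $D^2u(\nu,\tau)=0$ for $\tau$ tangent to $\de\Omega$. Moreover $D^2u(\nu,\nu)=\Delta u-H\de_\nu u=c\beta$. Thus
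\begin{equation}\label{hess}
D^2u(\nu,X)=c\beta\,X\cdot\nu\quad\text{ on }\de\Omega
\end{equation}
for every vector field $X$. Since $\nabla_\nu K\cdot\nu=0$ and $v=-cK\cdot\nu$ on $\de\Omega$, we get $\de_\nu v=D^2u(\nu,K)=-\beta v$. Hence $v\in\ker Q$.

If $v\equiv0$, then $K$ is tangent to $\de\Omega$. Its flow therefore preserves $\Omega$, and $u$ is constant along it.
\end{proof}

Let $P\subset\R^{n+1}$ be a subspace of dimension $k\ge2$, with orthonormal basis $e_1,\dots,e_k$ and orthogonal projection $\pi_P$. The group $O(P)$ is understood to act trivially on $P^\perp$. We set
\[y:=\pi_Px,\qquad\rho:=|y|,\qquad\omega:=\frac y\rho,\qquad\omega_j:=\omega\cdot e_j,\qquad\Omega_P:=\Omega\setminus P^\perp .\]
The functions $\omega_j$ are homogeneous of degree zero in $\R^{n+1}$, so their spherical gradient and Laplacian agree on $\Sp^n$ with the Euclidean ones. This gives, in $\Omega_P$,
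\begin{equation}\label{omega}
\begin{gathered}
\nabla\omega_j=\frac{e_j-\omega_j\omega}\rho,\qquad \sum_j|\nabla\omega_j|^2=\frac{k-1}{\rho^2},\\
\Delta\omega_j=-\frac{k-1}{\rho^2}\,\omega_j,\qquad\nabla\rho\cdot\nabla\omega_j=0 .
\end{gathered}
\end{equation}
The set $P^\perp\cap\Sp^n$ is empty or a submanifold of codimension $k\geq2$. Hence $\Omega_P$ is connected and $H^1(\Omega_P)=H^1(\Omega)$.

The next proposition is a restatement of Theorem \ref{teo:2}.

\begin{proposition}\label{prop:sym}
Assume that $v_{a,b}\equiv0$ for two linearly independent vectors $a,b$. Then either $m(u)\ge n+2$, or $\Omega$ is a geodesic ball and $u$ is a strictly decreasing function of the distance from its center.
\end{proposition}
\begin{proof}
Let $P$ be a subspace of maximal dimension $k$ such that $v_{a,b}\equiv0$ for all $a,b\in P$. By assumption $k\ge2$. By Lemma \ref{lem:ker}, $\Omega$ and $u$ are invariant under $SO(P)$, and so under $O(P)$, which has the same orbits. Since $\Omega\neq\Sp^n$, the number $d:=\dim P^\perp=n+1-k$ is at least one.

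Let $\mathcal V$ be the space of $O(P)$-invariant functions $h\in H^1(\Omega)$ with $h/\rho\in L^2(\Omega)$, and put
\[Q_1(h):=Q(h)+(k-1)\int_\Omega\frac{h^2}{\rho^2}.\]
For $h,\tilde h\in\mathcal V$ and $a,\tilde a\in P$ we have $(a\cdot\omega)h\in H^1(\Omega)$ and
\begin{equation}\label{split}
Q\big((a\cdot\omega)h,(\tilde a\cdot\omega)\tilde h\big)=\frac{a\cdot\tilde a}k\,Q_1(h,\tilde h),
\qquad Q\big((a\cdot\omega)h,\tilde h\big)=0 .
\end{equation}
Indeed the first left-hand side is an $O(P)$-invariant bilinear form in $(a,\tilde a)$, and its trace is $Q_1(h,\tilde h)$ by \eqref{omega}. The second changes sign under $y\mapsto-y$.

The invariance of $u$ gives $\pi_P\nabla u=(\omega\cdot\nabla u)\omega$. So for $a\in P$ and $b\in P^\perp$
\[v_{a,b}=(a\cdot\omega)h_b,\qquad h_b:=\rho\,b\cdot\nabla u-(b\cdot x)\,\omega\cdot\nabla u=\sum_j\omega_jv_{e_j,b}.\]
The field $\pi_P\nabla u$ is Lipschitz on $\bar\Omega$ and odd under $y\mapsto-y$, so it is $O(\rho)$. Hence $v_{e_j,b}=O(\rho)$, and both $h_b/\rho$ and $\nabla h_b$ are bounded in $\Omega_P$. Thus $h_b\in\mathcal V$, and by Lemma \ref{lem:ker} and \eqref{split}
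\begin{equation}\label{ker1}
Q_1(h_b,h)=0\quad\text{ for all }h\in\mathcal V .
\end{equation}
If $h_b\equiv0$ for some $b\ne0$, then $P\oplus\R b$ contradicts the maximality of $P$. So $\mathcal H:=\{h_b:b\in P^\perp\}$ has dimension $d$.

\medskip
\noindent{\bf Case 1:} $Q_1(h_0)<0$ for some $h_0\in\mathcal V$.

By \eqref{ker1}, $h_0\notin\mathcal H$ and $Q_1\le0$ on $\mathcal H\oplus\R h_0$. Since $Q(h)<Q_1(h)$ for $h\neq0$, the form $Q$ is negative definite on this space of dimension $d+1$. By \eqref{split} it is also negative definite on the $k$-dimensional space $\{(a\cdot\omega)h_0:a\in P\}$, and the two spaces are $Q$-orthogonal. Therefore $m(u)\ge d+1+k=n+2$.

\medskip
\noindent{\bf Case 2:} $Q_1\ge0$ on $\mathcal V$.

Let $h\in\mathcal H\setminus\{0\}$. Then $|h|\in\mathcal V$ and $Q_1(|h|)=Q_1(h)=0$, so $Q_1(|h|,\cdot)=0$ on $\mathcal V$. Averaging test functions over $O(P)$, we see that $|h|$ is a weak solution of
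\[-\Delta|h|+\Big(\frac{k-1}{\rho^2}-f'(u)\Big)|h|=0\quad\text{ in }\Omega_P .\]
As $\Omega_P$ is connected, the strong maximum principle shows that $h$ has no zero in $\Omega_P$. Evaluation at a point of $\Omega_P$ is thus injective on $\mathcal H$, and $d=1$.

Let $b$ be a unit vector spanning $P^\perp$ and let $\theta$ be the geodesic distance from $b$. Being connected, smooth and $O(P)$-invariant, $\Omega$ is a ball centered at $\pm b$ or a band $\{\theta_1<\theta<\theta_2\}$ with $0<\theta_1<\theta_2<\pi$. Moreover $u=U(\theta)$. From $x=\sin\theta\,\omega+\cos\theta\,b$ and $\nabla u=U'(\theta)(\cos\theta\,\omega-\sin\theta\,b)$ we find $h_b=-U'(\theta)$. So $U'$ does not vanish in $\Omega_P$. Since $u=0$ on $\de\Omega$, Rolle's theorem excludes the band. Hence $\Omega$ is a ball, and $\de_\nu u<0$ shows that $u$ strictly decreases away from its center.
\end{proof}

\section{The case $n\ge3$}\label{se:3}
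In this section we prove Theorem \ref{teo:1} for $n\ge3$, when its hypothesis reads $m(u)\le n-2$. For a subspace $P$ as in Section \ref{se:2} define $g^P:\bar\Omega\to P$ by
\begin{equation}\label{g}
g^P:=\rho\,\big(\pi_P\nabla u-(\omega\cdot\nabla u)\,\omega\big),
\end{equation}
with $g^P=0$ where $\rho=0$. We write $g=g^P$, $g_j=g\cdot e_j$ and $v_{ij}=v_{e_i,e_j}$. From the definitions,
\begin{equation}\label{gv}
g\cdot\omega=0,\qquad g_j=\sum_i\omega_iv_{ij},\qquad v_{ij}=\omega_ig_j-\omega_jg_i .
\end{equation}
Since $v_{ij}=O(\rho)$, the gradient of $g_j$ is bounded in $\Omega_P$, and so $g_j\in H^1(\Omega)$. Since $|g^P|\le\rho\|\nabla u\|_\infty$, the map $(P,x)\mapsto g^P(x)$ is continuous when $P$ varies among subspaces of a fixed dimension.

\begin{lemma}\label{lem:trace}
If $\dim P=k\geq 2$, then
\[\sum_{j=1}^kQ(g_j)=(3-k)\int_\Omega\frac{|g|^2}{\rho^2}.\]
\end{lemma}
\begin{proof}
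By \eqref{gv} the $v_{ij}$, $i<j$, are the components of the $2$-vector $v=\omega\wedge g$, and $|v|=|g|$. Fix a point of $\Omega_P$ and denote by a prime the derivative in a tangent direction. Then $v'=\omega'\wedge g+\omega\wedge g'$. The two terms are orthogonal, because their scalar product is
\[(\omega'\cdot\omega)(g\cdot g')-(\omega'\cdot g')(g\cdot\omega)=0.\]
Using $\omega\cdot g'=-\omega'\cdot g$ we obtain
\[|v'|^2=|g'|^2+|\omega'|^2|g|^2-2(\omega'\cdot g)^2 .\]
We sum this identity over an orthonormal basis of the tangent space. By \eqref{omega} we have $\sum_jg_j\nabla\omega_j=g/\rho$, and so
\[\sum_{i<j}|\nabla v_{ij}|^2=\sum_j|\nabla g_j|^2+(k-1)\frac{|g|^2}{\rho^2}-2\frac{|g|^2}{\rho^2}.\]
The remaining terms of $\sum_{i<j}Q(v_{ij})$ and of $\sum_jQ(g_j)$, in $\Omega$ and on $\de\Omega$, coincide since $|v|=|g|$. As $Q(v_{ij})=0$ by Lemma \ref{lem:ker}, the formula follows.
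\end{proof}

We take $k=3$, the smallest value for which the sum is nonpositive. The following lemma is a case of the one behind the center transversal theorem of \cite{D} and \cite{ZV}. We recall its proof.

\begin{lemma}\label{lem:top}
Let $\mathcal G$ be the Grassmannian of three-dimensional subspaces of $\R^{n+1}$, $n\geq 3$. Let $s_1,\dots,s_{n-2}:\mathcal G\to\R^{n+1}$ be continuous maps with $s_\ell(P)\in P$ for all $P$. Then they have a common zero.
\end{lemma}
\begin{proof}
The maps form a section of the sum of $n-2$ copies of the tautological bundle over the closed manifold $\mathcal G$. This bundle has rank $3(n-2)=\dim\mathcal G$. The number of zeros of a section transverse to the zero section is then, modulo $2$, independent of the section. If some continuous section had no zero, a smooth approximation would show that this number is even. So it suffices to exhibit a transverse section with a single zero.

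Let $b_1,\dots,b_{n-2}$ be orthonormal and consider $P\mapsto(\pi_Pb_1,\dots,\pi_Pb_{n-2})$. This section vanishes only at $P_0=\{b_1,\dots,b_{n-2}\}^\perp$. A subspace $P$ near $P_0$ is the graph of a linear map $T:P_0\to P_0^\perp$, and $\pi_Pb_\ell=T^*b_\ell+O(|T|^2)$. Since $T\mapsto(T^*b_\ell)_\ell$ is an isomorphism onto $P_0^{\,n-2}$, the zero is transverse.
\end{proof}

We come to the central step.

\begin{proposition}\label{prop:main}
Let $n\ge3$ and let $u$ be a solution to \eqref{P} with $m(u)\le n-2$. Then there is a three-dimensional subspace $P$ such that $v_{a,b}\equiv0$ for all $a,b\in P$.
\end{proposition}

Combined with Proposition \ref{prop:sym}, this gives Theorem \ref{teo:1} for $n\ge3$.

\begin{proof}
Apply Lemma \ref{lem:top} to
\[s_\ell(P):=\int_\Omega\varphi_\ell\,g^P\ \in P,\qquad\ell=1,\dots,n-2 .\]
We find $P$ such that $g_1,g_2,g_3$ are orthogonal to $\varphi_1,\dots,\varphi_{n-2}$. By \eqref{minmax} each $Q(g_j)$ is nonnegative, and by Lemma \ref{lem:trace} their sum is zero. Hence $g_j\in\ker Q$ for $j=1,2,3$. Since $g$ is of class $C^2$ in $\Omega_P$, we have there
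\[\Delta g_j=-f'(u)g_j .\]
We now take the Laplacian of the identity $\sum_j\omega_jg_j=0$. The sums $\sum_j\omega_j\Delta g_j$ and $\sum_jg_j\Delta\omega_j$ are multiples of $\omega\cdot g$, by the last equation and by \eqref{omega}. So they vanish, and what remains is
\begin{equation}\label{extra}
\sum_j\nabla\omega_j\cdot\nabla g_j=0\quad\text{ in }\Omega_P .
\end{equation}
Consider the vector field
\[Z:=|y|^2\pi_P\nabla u-(y\cdot\nabla u)\,y .\]
It is of class $C^2$ on $\bar\Omega$, it is tangent to $\Sp^n$, and $Z\cdot\nabla u=|g|^2$. In $\Omega_P$ we have $Z=\rho g=\rho^2\sum_jg_j\nabla\omega_j$. Therefore, by \eqref{omega} and \eqref{extra},
\[\dv Z=\rho^2\sum_j\nabla g_j\cdot\nabla\omega_j+\rho^2\sum_jg_j\Delta\omega_j+2\rho\sum_jg_j\nabla\rho\cdot\nabla\omega_j=0 .\]
By continuity $\dv Z=0$ in all of $\Omega$. Since $u=0$ on $\de\Omega$,
\[\int_\Omega|g|^2=\int_\Omega\dv(uZ)=0 .\]
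Thus $g\equiv0$, and by \eqref{gv} every $v_{ij}$ vanishes identically.
\end{proof}

\section{The case $n=2$}\label{se:4}
On $\Sp^2$ the rotation required by Proposition \ref{prop:sym} is found by counting nodal domains. The following proposition completes the proof of Theorem \ref{teo:1}.

\begin{proposition}
Let $n=2$ and let $u$ be a solution to \eqref{P} with $m(u)\le1$. Then $v_{a,b}\equiv0$ for two linearly independent vectors $a,b$.
\end{proposition}
\begin{proof}
As $c>0$, the function $u$ is positive near $\de\Omega$ and attains its maximum at some $x_0\in\Omega$. Let $a,b$ be a basis of $x_0^\perp$ and $v=v_{a,b}$. Both $K_{a,b}$ and $\nabla u$ vanish at $x_0$, so $v(x_0)=0$ and $\nabla v(x_0)=0$.

Suppose that $v\not\equiv0$. We use the following theorem of Hartman and Wintner \cite{HW}: a nontrivial solution of $\Delta v+Vv=0$ with $V$ bounded and continuous, on a connected surface, has near each of its zeros the form $\mathrm{Re}(\gamma z^\ell)+o(|z|^\ell)$ in a conformal coordinate, with $\gamma\neq0$ and $\ell\geq1$. At $x_0$ we have $\ell\ge2$. Hence there are four short rays issuing from $x_0$ on which $v$ has, in cyclic order, the signs $+,-,+,-$.

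If $\{v>0\}$ and $\{v<0\}$ were both connected, we could complete the two positive rays to a loop in $\{v>0\}\cup\{x_0\}$, and the two negative rays to a loop in $\{v<0\}\cup\{x_0\}$. These loops would meet only at $x_0$ and cross there, which is impossible on $\Sp^2$. So $v$ has three distinct nodal domains $D_1,D_2,D_3$.

The functions $w_i:=v\chi_{D_i}$ belong to $H^1(\Omega)$, are mutually $Q$-orthogonal, and satisfy $Q(w_i)=Q(v,w_i)=0$. Choose a nontrivial combination $w$ of $w_1$ and $w_2$ orthogonal to $\varphi_1$. Then $Q(w)=0$, and \eqref{minmax} gives $w\in\ker Q$. Since $w=0$ in $D_3$, this contradicts unique continuation.
\end{proof}

\section{Applications}\label{se:5}
We first turn to stable domains. For $q=2$ the next proposition is known, see \cite{EI} and \cite{CN}. We give a proof that treats all our exponents together.

\begin{proposition}\label{prop:stable}
Let $q=1$, or let $q\ge2$ with $(n-2)q<2n$. Let $\Omega$ be stable for $S_q$ and let $u>0$ attain $S:=S_q(\Omega)$. Put $f\equiv S$ if $q=1$ and $f(s)=S|s|^{q-2}s$ otherwise. Then $u$ solves \eqref{P} for some $c>0$, and
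\begin{equation}\label{second}
Q(\varphi)\ge(2-q)\,S\Big(\int_\Omega u^{q-1}\varphi\Big)^2
\quad\text{ for all }\varphi\in H^1(\Omega)\text{ with }\int_{\de\Omega}\varphi=0 .
\end{equation}
\end{proposition}
\begin{proof}
It is standard that a positive minimizer exists, solves $-\Delta u=f(u)$ and belongs to $C^3(\bar\Omega)$. Let $F(s)=\int_0^sf$.

Let $\xi\in C^\infty(\de\Omega)$ have zero integral. Choose smooth vector fields $X,Y$ on $\Sp^n$ with $X\cdot\nu=\xi$ and $Y\cdot\nu=1$ on $\de\Omega$. Let $\Phi_t$ be the composition of the flow of $X$ at time $t$ with the flow of $Y$ at time $\sigma(t)$. By the implicit function theorem there is a smooth $\sigma$, with $\sigma(0)=\sigma'(0)=0$, such that $\Omega_t:=\Phi_t(\Omega)$ has constant volume for small $t$. Given $\eta\in C^2(\bar\Omega)$ vanishing on $\de\Omega$, set
\[u_t:=(u+t\eta)\circ\Phi_t^{-1},\qquad\varphi:=\de_tu_t|_{t=0}=\eta-X\cdot\nabla u,\]
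\[E(t):=\int_{\Omega_t}\frac12|\nabla u_t|^2-F(u_t),\qquad N(t):=\frac qS\int_{\Omega_t}F(u_t).\]
Then $N(t)=1+qt\int_\Omega u^{q-1}\varphi+o(t)$, and $0<N(t)\le\int_{\Omega_t}|u_t|^q$ for small $t$. Hence
\[E(t)\ge\frac12S_q(\Omega_t)N(t)^{2/q}-\frac SqN(t),\]
with equality at $t=0$. Expanding in powers of $N(t)-1$ and using \eqref{stable}, we get
\begin{equation}\label{lower}
E(t)-E(0)\ge\frac{t^2}2(2-q)\,S\Big(\int_\Omega u^{q-1}\varphi\Big)^2+o(t^2).
\end{equation}
In particular $E'(0)=0$.

Let $\xi_t$ be the normal velocity of $\de\Omega_t$. It has zero integral, and $\de_tu_t=-\xi_t\de_\nu u_t$ on $\de\Omega_t$. An integration by parts gives, for any constant $c$,
\begin{equation}\label{first}
E'(t)=-\int_{\Omega_t}\big(\Delta u_t+f(u_t)\big)\de_tu_t+\frac12\int_{\de\Omega_t}\big(c^2-|\nabla u_t|^2\big)\xi_t .
\end{equation}
At $t=0$ this yields $\int_{\de\Omega}|\nabla u|^2\xi=0$ for every $\xi$ with zero integral. So $\de_\nu u$ is constant, and it is negative by Hopf's lemma. We call it $-c$ and use this $c$ in \eqref{first}. Note that $\varphi=c\xi$ on $\de\Omega$.

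Both expressions in parentheses in \eqref{first} now vanish at $t=0$. After pulling back by $\Phi_t$, only their derivatives contribute to $E''(0)$. At $t=0$ we have, using \eqref{hess} in the second line,
\begin{align*}
\frac d{dt}\Big[\big(\Delta u_t+f(u_t)\big)\circ\Phi_t\Big]&=\Delta\varphi+f'(u)\varphi &&\text{in }\Omega,\\
\frac d{dt}\Big[|\nabla u_t|^2\circ\Phi_t\Big]&=2\nabla u\cdot\nabla\varphi+2D^2u(\nabla u,X)=-2c(\de_\nu\varphi+\beta\varphi)&&\text{on }\de\Omega .
\end{align*}
Therefore
\[E''(0)=-\int_\Omega\big(\Delta\varphi+f'(u)\varphi\big)\varphi+\int_{\de\Omega}(\de_\nu\varphi+\beta\varphi)\varphi=Q(\varphi),\]
and \eqref{lower} gives \eqref{second} for this $\varphi$. Every $\varphi\in C^\infty(\bar\Omega)$ with $\int_{\de\Omega}\varphi=0$ arises in this way, by taking $\xi=\varphi/c$ and $\eta=\varphi+X\cdot\nabla u$. The general case follows by density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:3}]
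Spherical symmetrization preserves $L^q$ norms and does not increase the Dirichlet integral \cite{Sp}. So geodesic balls minimize $S_q$ among domains of the same volume, and they are stable.

Conversely, let $\Omega$ be stable. If $q=1$ or $q=2$, then by \eqref{second} the form $Q$ is nonnegative on a hyperplane of $H^1(\Omega)$, and $m(u)\le1$. If $q>2$, then $Q$ is nonnegative on the subspace where $\int_{\de\Omega}\varphi=\int_\Omega u^{q-1}\varphi=0$. Hence $m(u)\le2$, which is at most $n-2$ for $n\ge4$. In both cases Theorem \ref{teo:1} applies.
\end{proof}

We close with the example announced in the Introduction. Let $\theta$ be the distance from a fixed point of $\Sp^n$ and let $\Omega_\e=\{\e<\theta<\pi-\e\}$, with $0<\e<\frac\pi2$. The first Dirichlet eigenfunction $u=U(\theta)$ is even with respect to the equator. It therefore solves \eqref{P} with $f(u)=\lambda u$ and $\lambda=\lambda_1(\Omega_\e)$. Points have zero capacity, so $\lambda\to0$ as $\e\to0$.

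\begin{proposition}\label{prop:band}
If $\lambda_1(\Omega_\e)\le n$, then $m(u)=n+2$.
\end{proposition}
\begin{proof}
Theorem \ref{teo:2} gives $m(u)\ge n+2$. For the opposite inequality we expand in spherical harmonics of $\Sp^{n-1}$. Each harmonic of degree $\ell$ contributes to $m(u)$ the index of
\[Q_\ell(h):=Q(h)+\ell(\ell+n-2)\int_{\Omega_\e}\frac{h^2}{\sin^2\theta}\]
on functions $h=h(\theta)$. The functions vanishing at $\theta=\e$ and $\theta=\pi-\e$ form a subspace of codimension two, on which $Q_0$ is nonnegative and $Q_1$ is positive definite. Hence $Q_0$ has index at most two. Likewise the index and the nullity of $Q_1$ add up to at most two. By \eqref{ker1} the function $U'$ lies in the kernel of $Q_1$, so $Q_1$ has index at most one.

For $\ell\ge2$ we use $\psi=(\sin\theta)^{-n}$. Here $\beta=-(n-1)\cot\e$, and a direct computation gives
\[-\Delta\psi+\frac{2n}{\sin^2\theta}\,\psi=n\psi\ \text{ in }\Omega_\e,\qquad\de_\nu\psi+\beta\psi=(\cot\e)\,\psi\ \text{ on }\de\Omega_\e .\]
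Consequently
\[Q_\ell(h)\ge Q_2(h)=\int_{\Omega_\e}\psi^2\Big|\nabla\frac h\psi\Big|^2+(n-\lambda)\int_{\Omega_\e}h^2+\cot\e\int_{\de\Omega_\e}h^2\ge0 .\]
The harmonics of degree zero and one span spaces of dimension $1$ and $n$ respectively. It follows that $m(u)\le2+n$.
\end{proof}

\end{document}
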